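# On the field cut out by the ℓ-adic polylogarithms of a number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the field generated by all $\ell$-power roots of the elements of a number field $K$. We prove that the Kummer–Heisenberg measures at the $K$-rational points of $\mathbf P^1-\{0,1,\infty\}$ cut out exactly the maximal abelian pro-$\ell$ extension of $L$. This extension is therefore generated by radicals of the binomials $1-z^{1/\ell^n}$ with $z\in K$. The result holds for every $K$ and every prime $\ell$.

## 1. Introduction

Let $K\subset\mathbb C$ be a number field and $\ell$ a prime. The $\ell$-adic analogue of $\log z$ is the Kummer cocycle $\rho_z:G_K\to\mathbb Z_\ell$. These cocycles, together with the cyclotomic character $\chi$, cut out the field
$$L=K(\mu_{\ell^\infty},\ z^{1/\ell^\infty}: z\in K^\times).$$
The analogues of $Li_m(z)$ are the polylogarithmic characters $\tilde\chi^z_m:G_K\to\mathbb Z_\ell$ of Nakamura and Wojtkowiak [NW1], attached to a path from $\overrightarrow{01}$ to $z\in K-\{0,1\}$. They are the moments of the Kummer–Heisenberg measure:
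$$\tilde\chi_m^z(\sigma)=\int_{\mathbb Z_\ell}a^{m-1}\,d\boldsymbol\kappa_z(\sigma)(a)\qquad(m\ge1).$$
On $G_L$, the reduction of $\tilde\chi^z_m$ modulo $\ell^n$ is the Kummer character of
$$\prod_{a=0}^{\ell^n-1}\bigl(1-\zeta_{\ell^n}^az^{1/\ell^n}\bigr)^{a^{m-1}}\in L^\times. \tag{1}$$
Hence $\boldsymbol\kappa_z$ induces a homomorphism on $\mathrm{Gal}(L^{\rm ab}_\ell/L)$, where $L^{\rm ab}_\ell$ is the maximal abelian pro-$\ell$ extension of $L$.

The distribution formulas of [NW] are identities satisfied by these measures. In the present paper we determine how much of the Galois group the measures detect.

**Theorem 1.** *For every number field $K$ and every prime $\ell$, the homomorphism*
$$\mathrm{Gal}(L^{\rm ab}_\ell/L)\longrightarrow\prod_{z\in K-\{0,1\}}\mathbb Z_\ell[[\mathbb Z_\ell]],\qquad\sigma\mapsto(\boldsymbol\kappa_z(\sigma))_z,$$
*is injective. Consequently,*
$$L^{\rm ab}_\ell=L\bigl((1-\theta)^{1/\ell^\infty}\ :\ \theta^{\ell^n}\in K-\{0,1\}\text{ for some }n\ge0\bigr).$$

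This is a theorem of Kronecker–Weber type for $L$. The points $z$ range only over the ground field, whereas $L$ contains fields of unbounded degree, whose units and class groups must all be accounted for.

We compare both sides with the cocycles of $G_K$ that take values in symmetric powers of Kummer extensions. We call these *logarithmic cocycles* (Definition 3). The proof has three parts.

- There is no nontrivial polynomial identity among $z$, $1-z$ and the real polylogarithms of $z$ that is linear in $1-z$ (Lemma 5). This is proved with the large sieve in §§5–6.
- An element of $G_L$ killed by all $\boldsymbol\kappa_z$ is killed by all logarithmic cocycles (Theorem 4).
- Logarithmic cocycles separate $\mathrm{Gal}(L^{\rm ab}_\ell/L)$ (Theorem 7). This part is Iwasawa-theoretic. It uses the $\mathbb Q_\ell$-paths on $\mathbb G_m$ fixed by Frobenius elements, and needs no hypothesis on $\mu$-invariants or class numbers.

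**Remark 2.** Wojtkowiak [W] and Douai–Wojtkowiak [DW] showed that suitable combinations of $\ell$-adic polylogarithms are cocycles, in analogy with Beilinson–Deligne [BD]. Anderson–Ihara [AI] described the field cut out by the pro-$\ell$ fundamental group of $\mathbf P^1-\{0,1,\infty\}$ by higher circular units, which are radicals nested to arbitrary depth. In Theorem 1 the base point varies and only two layers of radicals occur.

On the motivic side, Kupers–Rudenko–Sierra [KRS] recently proved that *multiple* polylogarithms generate the mixed Tate motives over $K$. We need a statement about classical polylogarithms (see Remark 6), and we do not use their theorem. The obstruction met in §4 is a torsion submodule of an Iwasawa module. It is of the kind that Greenberg's pseudo-nullity conjecture excludes for multiple $\mathbb Z_\ell$-extensions (cf. [Mc]).

**Notation and conventions.** Let $d=[K:\mathbb Q]$, let $O$ be the ring of integers of $K$, and let $\mathrm N$ be the absolute norm. We write $V=K^\times\otimes\mathbb Q$ additively, and use the same letter for an element of $K^\times$ and its image in $V$. A homogeneous *polynomial* on $V$ is the diagonal restriction of an arbitrary real-valued $\mathbb Q$-multilinear form. It may involve infinitely many coordinates.

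For each archimedean place $v$ we fix a corresponding embedding $z\mapsto z_v\in\mathbb C$. Zagier's real polylogarithms [Z] are
$$P_j(x)=\mathrm{Re}_j\sum_{i=0}^{j-1}\frac{2^iB_i}{i!}(\log|x|)^i\,Li_{j-i}(x).$$
Here $B_i$ are the Bernoulli numbers, and $\mathrm{Re}_j$ is the real part for odd $j$ and the imaginary part for even $j$. Thus $P_1(x)=-\log|1-x|$. For $j\ge2$, the function $P_j$ is continuous on $\mathbb C$ and $P_j(1/x)=(-1)^{j-1}P_j(x)$. *Pairs $(v,j)$ with $v$ real and $j$ even are always omitted.*

Finite sets of places denoted by $S,S',\Sigma$ contain the places above $\ell$ and $\infty$. All cocycles are continuous.

## 2. Motivic polylogarithms (review)

We recall the facts we need from [DG] and [BD]; see also [D]. The category $\mathrm{MT}(K)$ of mixed Tate motives over $K$ has a graded pro-nilpotent fundamental Lie algebra $\mathfrak u=\prod_{n\ge1}\mathfrak u_n$. The degree $n$ part of $\mathfrak u^{\rm ab}$ is dual to $K_{2n-1}(K)\otimes\mathbb Q$. In particular $\mathfrak u_1=V^*$. Put $\mathfrak i=\prod_{n\ge2}\mathfrak u_n$, and let $[\mathfrak i,\mathfrak i]$ be its closed commutator ideal.

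**(a)** Let $\mathrm{MT}(O_S)\subset \mathrm{MT}(K)$ be the subcategory of motives unramified outside $S$. Its groups $\mathrm{Ext}^2$ vanish. For $n\ge1$, the realization map
$$\mathrm{Ext}^1_{\mathrm{MT}(O_S)}(\mathbb Q(0),\mathbb Q(n))\otimes\mathbb Q_\ell\to H^1(O_S,\mathbb Q_\ell(n))$$
is bijective. This is Kummer theory for $n=1$, and is due to Soulé for $n\ge2$ ([S], [DF]).

**(b)** Let $\mathfrak{pol}$ be the completed free Lie algebra on $X,Y$ modulo the brackets that contain $Y$ at least twice. It is a quotient of the motivic fundamental Lie algebra of $\mathbf P^1-\{0,1,\infty\}$ at $\overrightarrow{01}$, and $\mathfrak u$ acts trivially on it. The action on the corresponding torsor of paths to $z$ is given by a graded Lie homomorphism $\mathfrak u\to\mathfrak{pol}$. With suitable sign conventions it has the form
$$\xi=(\xi_n)_n\longmapsto\xi_1(z)X+\sum_{n\ge1}\mathrm{li}_n(z)(\xi_n)\,(\mathrm{ad}X)^{n-1}Y,\qquad\mathrm{li}_1(z)(\xi_1)=\xi_1(1-z).$$
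Hence $\mathrm{li}_n(z)$ vanishes on $[\mathfrak i,\mathfrak i]$. Moreover, for $\xi,\xi'\in\mathfrak u_1$ and $\xi''\in\mathfrak u_n$ with $n\geq 2$,
$$\begin{aligned}\mathrm{li}_2(z)([\xi,\xi'])&=\xi(z)\xi'(1-z)-\xi'(z)\xi(1-z),\\ \mathrm{li}_{n+1}(z)([\xi,\xi''])&=\xi(z)\,\mathrm{li}_n(z)(\xi'').\end{aligned}\tag{2}$$

**(c)** For $j\ge2$, the real Hodge realizations give elements $s_{v,j}\in\mathfrak u_j(\mathbb R)$ with $\mathrm{li}_j(z)(s_{v,j})=P_j(z_v)$. On $K_{2j-1}(K)$ they induce nonzero multiples of the components of the regulator. By Borel's theorem [B], their images form a basis of the degree $j$ part of $\mathfrak u^{\rm ab}(\mathbb R)$.

**(d)** Fix an isomorphism over $\mathbb Q_\ell$ between the $\ell$-adic and the graded fibre functors. An element $\sigma\in G_L$ acts trivially on Tate and Kummer motives. It therefore acts on all realizations as $\exp\xi$ for some $\xi\in\mathfrak i(\mathbb Q_\ell)$. By [NW, §4], $\sigma$ acts trivially on the torsor in (b) exactly when all $\tilde\chi^z_m(\sigma)$ vanish. So $\boldsymbol\kappa_z(\sigma)=0$ if and only if $\mathrm{li}_n(z)(\xi_n)=0$ for all $n$.

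Given $z_1,\dots,z_r\in K^\times$, let $\mathcal K$ be the Kummer extension of $\mathbb Q(0)$ by $\mathbb Q(1)^r$ with classes $z_1,\dots,z_r$. The fibre over $1$ of its realization $\mathcal K_\ell$ is an affine space $\mathbb A\cong\mathbb Q_\ell^r$. Its points are tuples of $\mathbb Q_\ell$-paths on $\mathbb G_m$ ending at the $z_i$, and $g\in G_K$ acts by
$$x\mapsto\chi(g)x+\rho(g),\qquad\rho=(\rho_{z_1},\dots,\rho_{z_r}).\tag{3}$$
For $x\in\mathbb A$ put $\delta_x=x^k\in\mathrm{Sym}^k\mathcal K_\ell$. Then $g\delta_x=\delta_{gx}$. Applying linear forms to $\delta_x$ gives all polynomial functions of $x$ of degree at most $k$.

**Definition 3.** A *logarithmic cocycle* is a 1-cocycle $G_K\to(\mathrm{Sym}^k\mathcal K_\ell)(n)$, unramified outside a finite set, for some $z_1,\dots,z_r$, some $k\ge0$ and some $n\ge1$.

The group $G_L$ acts trivially on these modules. So the value of such a cocycle at $\sigma\in G_L$ depends only on its cohomology class.

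## 3. Polylogarithms and logarithmic cocycles

**Theorem 4.** *Let $\sigma\in G_L$ satisfy $\boldsymbol\kappa_z(\sigma)=0$ for all $z\in K-\{0,1\}$. Then every logarithmic cocycle vanishes at $\sigma$.*

The arithmetic input is the following lemma, whose proof occupies §§5–6.

**Lemma 5.** *Let $n\ge2$. Let $H:V\times V\to\mathbb R$ be a homogeneous polynomial of degree $n-1$ in the first variable and linear in the second. For $2\le j\le n$, let $p_{v,j}$ be homogeneous polynomials of degree $n-j$ on $V$. If*
$$H(z;1-z)+\sum_{v,j}p_{v,j}(z)P_j(z_v)=0\qquad\text{for all }z\in K-\{0,1\},\tag{4}$$
*then $H=0$ and all $p_{v,j}=0$.*

**Proof of Theorem 4 assuming Lemma 5.** We first show, for $n\ge2$, that
$$\text{the forms }\mathrm{li}_n(z)\text{ span the annihilator of }[\mathfrak i,\mathfrak i]\cap\mathfrak u_n.\tag{5}$$
This assertion is unchanged by extension of scalars. So let $\xi\in\mathfrak u_n(\mathbb R)$ be killed by all $\mathrm{li}_n(z)$. We must show that $\xi\in[\mathfrak i,\mathfrak i]$.

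By (c), $\mathfrak u(\mathbb R)$ is topologically generated by $\mathfrak u_1$ and the $s_{v,j}$. The operators $\mathrm{ad}(\mathfrak u_1)$ commute with each other on $\mathfrak i/[\mathfrak i,\mathfrak i]$. Hence this module is topologically generated by the $s_{v,j}$ and $[\mathfrak u_1,\mathfrak u_1]$. By linear compactness, $\xi$ is congruent modulo $[\mathfrak i,\mathfrak i]$ to the image under iterated brackets of elements
$$p_{v,j}\otimes s_{v,j}\quad\bigl(p_{v,j}\in(\mathrm{Sym}^{n-j}V)^*\bigr),\qquad\Psi\in(\mathrm{Sym}^{n-2}V\otimes\wedge^2V)^*.$$
Put $H(x;y)=\Psi(x^{n-2}\otimes x\wedge y)$. By (2) and (c), the equations $\mathrm{li}_n(z)(\xi)=0$ are exactly (4). So Lemma 5 gives $p_{v,j}=0$ and $H=0$.

The polynomial de Rham complex is exact in positive weight. So the tensors $x^{n-2}\otimes x\wedge y$ span the kernel of
$$\mathrm{Sym}^{n-2}V\otimes\wedge^2V\to\mathrm{Sym}^{n-3}V\otimes\wedge^3V,$$
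where the target is zero if $n=2$. Thus $\Psi$ factors through this map. By the Jacobi identity its image in $\mathfrak i/[\mathfrak i,\mathfrak i]$ is zero. This proves (5).

By (d) and (5), $\sigma$ acts through $\exp[\mathfrak i,\mathfrak i]$. Let $M=(\mathrm{Sym}^k\mathcal K)(n)$ with $n\geq 1$. Since $\mathfrak i$ acts trivially on $M$, it acts commutatively on every extension of $\mathbb Q(0)$ by $M$. Hence the cocycle of such an extension vanishes at $\sigma$.

Finally, take $S$ so that $M$ and a given logarithmic cocycle are unramified outside $S$. Induction on the length of $M$, using (a), shows that the classes of motivic extensions span $H^1(O_S,M_\ell)$. The theorem follows. ∎

**Remark 6.** The intermediate statement (5) is the depth one case of Goncharov's depth conjecture for $\mathrm{MT}(K)$. Its right side contains $K_{2n-1}(K)\otimes\mathbb Q$, so it also yields Zagier's determinant formula for $\zeta_K(n)$. For $n\le4$ that formula goes back to Zagier, Goncharov and Goncharov–Rudenko; see [D].

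Statement (5) does not by itself give Theorem 1. A priori, the Galois group could have a large part on which all logarithmic cocycles vanish. We exclude this next.

## 4. Passage to the Kummer tower

**Theorem 7.** *If every logarithmic cocycle vanishes at $\sigma\in G_L$, then $\sigma$ acts trivially on $L^{\rm ab}_\ell$.*

Fix such a $\sigma$. Put $K_1=K(\mu_{2\ell})$. Let $K_\Sigma$ be the maximal pro-$\ell$ extension of $K_1$ unramified outside $\Sigma$, and let $G_\Sigma=\mathrm{Gal}(K_\Sigma/K_1)$. We use the following standard facts [NSW, Chapters VIII and X].

- The group $G_\Sigma$ is finitely presented and has cohomological dimension at most $2$.
- Poitou–Tate duality holds for its finite $\ell$-primary modules.
- If $K(\mu_{\ell^\infty})\subset F\subset K_\Sigma$, then $H_2(\mathrm{Gal}(K_\Sigma/F),\mathbb Z_\ell)=0$. This is the weak Leopoldt theorem.

Let $S$ contain at least two finite places, and let $z_1,\dots,z_{r-1}$ be a basis of $O_S^\times$ modulo torsion. Choose $z_r\in K^\times$ with valuation $1$ at some prime $\mathfrak p\notin S$. Choose $S'\supset S$ so that $z_r$ is an $S'$-unit. Set
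$$L_S=K(\mu_{\ell^\infty},z_1^{1/\ell^\infty},\dots,z_{r-1}^{1/\ell^\infty}),\qquad L'=L_S(z_r^{1/\ell^\infty}),$$
$$\Lambda=\mathbb Z_\ell[[\mathrm{Gal}(L_S/K_1)]],\qquad\Lambda'=\mathbb Z_\ell[[\mathrm{Gal}(L'/K_1)]],\qquad\Gamma=\mathrm{Gal}(L'/K).$$
The group $\Gamma$ acts faithfully on $\mathbb A$ by (3). The rings $\Lambda,\Lambda'$ are Iwasawa algebras of poly-$\mathbb Z_\ell$ groups, so they are Noetherian local domains.

The extension $L'/L_S$ is totally ramified above $\mathfrak p$ and has group $\mathbb Z_\ell$. Let $1+t$ be a generator of this group. Then $t\Lambda'=\Lambda't$ and $\Lambda'/t\Lambda'=\Lambda$.

Consider the left modules
$$X_\Sigma=\mathrm{Gal}(K_\Sigma/L_S)^{\rm ab}=H_1(G_\Sigma,\Lambda)\qquad(\Sigma\supset S),$$
$$X'_\Sigma=\mathrm{Gal}(K_\Sigma/L')^{\rm ab}=H_1(G_\Sigma,\Lambda')\qquad(\Sigma\supset S').$$
For $a\in L^\times$ and $S$ large, we have $a\in L_S$ and $a^{1/\ell^\infty}\subset K_S$. It therefore suffices to show that $\sigma=0$ in $X_S$.

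**Lemma 8.** *There is $\lambda\in\Lambda'-t\Lambda'$ with $\lambda\sigma=0$ in $X'_{S'}$.*

*Proof.* Let $I$ be the augmentation ideal of $\mathbb Z_\ell[[G_{S'}]]$, and put $\mathcal Y=\Lambda'\otimes_{\mathbb Z_\ell[[G_{S'}]]} I$. The map $g\mapsto1\otimes(g-1)$ embeds $X'_{S'}$ in $\mathcal Y$. Homomorphisms $\mathcal Y\to\Lambda'$ are the same as cocycles $G_{S'}\to\Lambda'$.

We claim that these cocycles vanish at $\sigma$. By Shapiro's lemma it is enough to treat a finitely ramified cocycle $\mathfrak c:G_K\to\mathbb Z_\ell[[\Gamma]]$. Compose $\mathfrak c$ with the map $\nu\mapsto\nu\delta_0\in(\mathrm{Sym}^k\mathcal K_\ell)(n)$. The result is a logarithmic cocycle. So the measure $\nu=\mathfrak c(\sigma)$ satisfies
$$\int_\Gamma\chi(g)^nf(\rho(g))\,d\nu(g)=0$$
for all $n\ge1$ and all polynomials $f$. The map $(\chi,\rho)$ embeds $\Gamma$ in $\mathbb Z_\ell^\times\times\mathbb Z_\ell^r$, so these integrands span a dense space of continuous functions. Hence $\nu=0$.

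A finitely generated torsion-free module over a Noetherian domain embeds in a free module. Therefore $\lambda\sigma=0$ for some $\lambda\ne0$.

It remains to remove factors of $t$ from $\lambda$. A free resolution of $I$ of length one presents $\mathcal Y$ as the cokernel of right multiplication by a matrix $J$ over $\Lambda'$. The kernel of $J\bmod t$ is $H_2(G_{S'},\Lambda)$, which is zero by the weak Leopoldt theorem.

Represent $\sigma$ by a row vector $y$, so that $\lambda y=y'J$ for some $y'$. If $\lambda=t\lambda_1$, then $y'J\equiv0\pmod t$. Hence $y'=ty'_1$, and so $\lambda_1y=y_1'J$. Since $\bigcap_kt^k\Lambda'=0$, this process ends with an annihilator outside $t\Lambda'$. ∎

Call a prime $\mathfrak q\notin S'$ of $K$ *admissible* if it splits completely in $K_1$ and $z_r$ is not an $\ell$-th power modulo $\mathfrak q$. The point of the next lemma is that one $\lambda$ works for all admissible primes.

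**Lemma 9.** *Let $\mathfrak q$ be admissible and $\Sigma=S'\cup\{\mathfrak q\}$. Then $\lambda\sigma=0$ in $X'_\Sigma$.*

*Proof.* Fix a prime of $K_\Sigma$ above $\mathfrak q$. Let $\tau$ generate its inertia group, let $\phi\in\Gamma$ be its Frobenius, and let $D\subset\Gamma$ be the closed subgroup generated by $\phi$. In $X'_\Sigma$ we have $\phi\tau=\chi(\phi)\tau$.

The kernel of $X'_\Sigma\to X'_{S'}$ is $\mathbb Z_\ell[[\Gamma]]\tau$. So by Lemma 8, $\lambda\sigma=\nu\tau$ for some measure $\nu$ on $\Gamma$.

The element $\phi$ has a unique fixed point in $\mathbb A$, namely
$$x=\rho(\phi)/(1-\chi(\phi)).$$
We claim that the stabilizer of $x$ in $\Gamma$ is exactly $D$. By admissibility, $\rho_{z_r}(\phi)$ is a unit. If $gx=x$, then $(1-\chi(g))x=\rho(g)$ is integral. Looking at the last coordinate, we get $\chi(g)\equiv1$ modulo $\chi(\phi)-1$. Since $\chi(\phi)\in1+2\ell\mathbb Z_\ell$, this gives $\chi(g)\in\chi(D)$. An element fixing $x$ is determined by its value under $\chi$, so $g\in D$. Thus $g\mapsto gx$ embeds $\Gamma/D$ in $\mathbb A$.

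Take a $\Sigma$-unit with nonzero valuation at $\mathfrak q$. By (a), for each $k$ its Kummer class lifts to a cocycle $\mathfrak c$ with values in $(\mathrm{Sym}^k\mathcal K_\ell)(1)$, unramified outside $\Sigma$. The restriction of $\mathfrak c$ to $G_{L'}$ is a $\Gamma$-equivariant homomorphism on $X'_\Sigma$.

The vector $\mathfrak c(\tau)$ is nonzero, and it is fixed by $\phi$ once the Tate twist is removed. The fixed space of $\phi$ in $\mathrm{Sym}^k\mathcal K_\ell$ is the line through $\delta_x$. So after scaling, $\mathfrak c(\tau)=\delta_x$. Therefore
$$0=\lambda\,\mathfrak c(\sigma)=\mathfrak c(\nu\tau)=\int_\Gamma\chi(g)\,\delta_{gx}\,d\nu(g).$$
This holds for every $k$, and polynomials are dense among continuous functions on the compact set $\Gamma x$. Hence the image of the measure $\chi\nu$ on $\Gamma/D$ is zero. The function $g\mapsto\chi(g)^{-1}g\tau$ factors through $\Gamma/D$, and its integral against $\chi\nu$ is $\nu\tau$. So $\nu\tau=0$. ∎

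**Proof of Theorem 7.** Let $\bar\lambda\neq0$ be the image of $\lambda$ in $\Lambda$. Consider the exact sequence of right modules
$$0\to\Lambda\xrightarrow{\ \bar\lambda\cdot\ }\Lambda\to A\to0.\tag{6}$$
In cohomology we regard them as left modules through inversion. Since $H_2(G_\Sigma,\Lambda)=0$, the connecting map identifies $H_2(G_\Sigma,A)$ with the kernel of $\bar\lambda$ on $X_\Sigma$, compatibly in $\Sigma$.

By Lemma 8, $\sigma$ corresponds to a class $u\in H_2(G_S,A)$. By Lemma 9, $u$ lifts to $H_2(G_{S'\cup\{\mathfrak q\}},A)$ for every admissible $\mathfrak q$. We must show that $u=0$.

Passing to the limit over the finite quotients of $A$, Poitou–Tate duality gives exact sequences
$$\bigoplus_{w}H^0(K_{1,w},A(1))\to H_2(G_\Sigma,A)\to H^1(G_\Sigma,A(1))\to\bigoplus_{w}H^1(K_{1,w},A(1)).\tag{7}$$
Here $w$ runs over the finite places of $K_1$ above $\Sigma$. The middle map is the natural map from compactly supported $H^1$ to $H^1$. So the image of a lift of $u$ is the inflation of the image $[\mathfrak c]\in H^1(G_S,A(1))$ of $u$. It follows that $[\mathfrak c]$ is locally trivial above every admissible prime.

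Let $g\in\mathrm{Gal}(K_S/L_S)$, and let $A_0$ be a finite quotient of $A(1)$. Choose a finite Galois extension $F/K_1$ in $K_S$ through which both the action on $A_0$ and the induced cocycle factor. The field $K_1(z_r^{1/\ell})$ is ramified above $\mathfrak p$, so it is linearly disjoint from $F$ over $K_1$.

By Chebotarev's theorem, $g|_F$ is therefore the Frobenius of a prime above an admissible $\mathfrak q$. Local triviality shows that the image of $\mathfrak c(g)$ lies in $(g-1)A_0=0$. As $A_0$ was arbitrary, $\mathfrak c(g)=0$. Thus $[\mathfrak c]$ comes from $H^1(\mathrm{Gal}(L_S/K_1),A(1))$.

A closed subgroup $D$ of $\mathrm{Gal}(L_S/K_1)$ is a torsion-free $\ell$-adic Lie group, hence a Poincaré duality group. Since $\Lambda(1)$ is a free compact $\mathbb Z_\ell[[D]]$-module, we have $H^i(D,\Lambda(1))=0$ for $i<\dim D$. By (6),
$$H^i(D,A(1))=0\qquad(i<\dim D-1).$$

The whole group has dimension $r\ge3$, so $[\mathfrak c]=0$. Each decomposition group at a finite place above $S$ has dimension at least $2$, because some $S$-unit has nonzero valuation there. So the first term of (7) vanishes for $\Sigma=S$. We conclude that $u=0$. ∎

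**Proof of Theorem 1.** Injectivity is the combination of Theorems 4 and 7. If $\sigma\in G_L$ fixes all $\ell$-power roots of the numbers $1-\theta$, then all $\boldsymbol\kappa_z(\sigma)$ vanish by (1). This gives the description of $L_\ell^{\rm ab}$. ∎

## 5. Polynomial identities in $z$ and $1-z$

It remains to prove Lemma 5. We fix $n$, $H$ and $p_{v,j}$ satisfying (4). We write $\iota=(v,j)$ for $2\le j\le n$, and $g_\iota(z)=P_j(z_v)$.

Choose $\alpha\in O$ generating a positive power of a prime ideal that lies over a completely split rational prime. Then the ratio of the images of $\alpha$ under two distinct embeddings of $K$ is never a root of unity.

**Lemma 10.** *Let $\eta,\beta\in O-\{0\}$ with $\beta$ prime to $2\alpha\eta$. Then $H(\eta;\beta)=0$, and $p_\iota(\eta)=0$ for all $\iota$.*

**Proof of Lemma 5 assuming Lemma 10.** A polynomial that vanishes on a nonempty subsemigroup of $V$ vanishes on its linear span. Taking $\beta=1$, we get $p_\iota=0$. Hence $H(z;1-z)=0$ for all $z$.

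Let $T_0$ be the set of primes dividing $2\alpha$. For each prime $\mathfrak p$ choose $y_{\mathfrak p}\in V$ with divisor $\mathfrak p$, and put $h_{\mathfrak p}(x)=H(x;y_{\mathfrak p})$.

Let $T\supset T_0$ be finite, and let $x$ lie in the span of the $T$-units. By Lemma 10, $H(x;y)=0$ whenever $y$ has valuation zero on $T$. Therefore
$$H(x;y)=\sum_{\mathfrak p}h_{\mathfrak p}(x)\,\mathrm{ord}_{\mathfrak p}(y),$$
and for $\mathfrak p\notin T_0$ the polynomial $h_{\mathfrak p}$ vanishes on the hyperplane $\mathrm{ord}_{\mathfrak p}=0$.

The same is true for $\mathfrak p\in T_0$. Indeed, consider the nonzero integers $z$ that are congruent to $1$ modulo $\mathfrak p$ and divisible by the other primes of $T_0$. They form a semigroup spanning that hyperplane. For such $z\neq1$, the equation $H(z;1-z)=0$ reads $h_{\mathfrak p}(z)\,\mathrm{ord}_{\mathfrak p}(1-z)=0$.

Finally, let $\mathfrak p$ be arbitrary, and let $z$ have a pole at $\mathfrak p$ and no other pole. At each zero of $1-z$ the element $z$ is a unit. So the equation now reads $h_{\mathfrak p}(z)\,\mathrm{ord}_{\mathfrak p}(z)=0$. These $z$ form a semigroup spanning $V$. Hence $h_{\mathfrak p}=0$, and $H=0$. ∎

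From now on we fix $\eta$ and $\beta$. We put $\mathfrak g=2\alpha\eta O$ and
$$\alpha_e=2^{e_1}\alpha^{e_2}\eta^{e_3}\qquad(e\in\mathbb Z_{\ge1}^3).$$
We shall average the square of (4) over points $z$ close to $\alpha_e$ for which the numerator of $1-z$ splits into three factors. In this section we study the limit of that average, and in §6 we justify the approximation.

Let $\mathcal P$ be the space of real polynomials in $e$ of degree at most $n$.

**Lemma 11.** *There is a finite set $E\subset\mathbb Z^3_{\ge1}$ with the following property. If $q_0,q_{v,j}\in\mathcal P$ $(1\le j\le n)$ satisfy*
$$q_0(e)+\sum_{v,j}q_{v,j}(e)P_j((\alpha_e)_v)=0\qquad(e\in E),$$
*then they are all zero.*

*Proof.* The tuples $(q_0,q_{v,j})$ form a finite-dimensional space. So it is enough to prove the conclusion when the identity holds for all $e$.

Fix $(e_2,e_3)$ such that $x=\alpha^{e_2}\eta^{e_3}$ has $d$ distinct conjugates. For each $e_3$ this excludes only finitely many $e_2$, so such pairs are Zariski dense.

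Apply the inversion formula, together with $P_1(y)=P_1(1/y)-\log|y|$, and expand for large $e_1$. We obtain $\sum_{m\ge0}2^{-me_1}Q_m(e_1)=0$, where for $m\ge1$
$$Q_m=\sum_{v,j}(-1)^{j-1}q_{v,j}(e)\,\mathrm{Re}_j(x_v^{-m})\sum_{i=0}^{j-1}\frac{2^iB_i}{i!}\bigl(-\log|(\alpha_e)_v|\bigr)^im^{i-j}.$$
The $Q_m$ are polynomials in $e_1$ of bounded degree, and their coefficients grow at most exponentially in $m$. The first nonzero one would dominate the sum as $e_1\to\infty$. So they all vanish.

The sequences $m\mapsto y^{-m}m^{-i}$, for distinct pairs $(y,i)$, are linearly independent. Given $e$ and $v$, suppose that $j$ is maximal with $q_{v,j}(e)\ne0$. Then $x_v^{-m}m^{-j}$ occurs in $Q_m$ with nonzero coefficient, which is impossible. So all $q_{v,j}$ vanish, and then so does $q_0$. ∎

Fix such an $E$, and give $\mathcal P$ the norm of $\ell^2(E)$. Choose $R_0$ larger than all $\bigl|\log|(1-\alpha_e)_v|\bigr|$ $(e\in E)$ and all $\bigl|\log|\beta_v|\bigr|$. Put
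$$\mathsf B=\{x\in(K\otimes\mathbb R)^\times:\ \bigl|\log|x_v|\bigr|\le R_0\text{ for all }v\}.$$
For $w\ge2$, let $\mathfrak w$ be the product of the primes $\mathfrak p\nmid\mathfrak g$ of norm at most $w$. Give $\mathbb B=\mathsf B\times O/\mathfrak w$ the Haar measure of total mass one. Define
$$k_e(x_1,x_2)=\mathbf 1_{\mathsf B}\Bigl(\frac{1-\alpha_e}{x_1x_2}\Bigr)\,\omega_{\mathfrak w}(x_1x_2),\qquad\omega_{\mathfrak w}(q)=\prod_{\mathfrak p\mid\mathfrak w,\ \mathfrak p\mid q}(1-\mathrm N\mathfrak p^{-1})^{-1}.$$
The first factor uses the archimedean components, and the second uses the residue classes. For real $u\in L^2(\mathbb B)$ put
$$\Phi_e(u)=\iint k_e(x_1,x_2)\bigl(3u(x_1)^2+6u(x_1)u(x_2)\bigr)\,dx_1dx_2.$$

**Lemma 12.** *There is $c_0>0$, independent of $w$, such that for all $y\in L^2(\mathbb B)\otimes\mathcal P$ and all $f_\iota\in\mathcal P$,*
$$\sum_{e\in E}\Phi_e\Bigl(y(\cdot\,;e)+\tfrac13\sum_\iota f_\iota(e)g_\iota(\alpha_e)\Bigr)\ge c_0\Bigl(\|y\|^2+\sum_\iota\|f_\iota\|^2\Bigr).$$

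*Proof.* Haar measure in $x_1,x_2$ induces a measure on the triples in $\mathsf B^3$ with product $1-\alpha_e$. This measure is symmetric in the three entries. Its one-variable marginal has a density $b_e$ bounded below on $\mathsf B$, by the choice of $R_0$.

On $(O/\mathfrak w)^3$ consider the density $\prod_{\mathfrak p\mid\mathfrak w}\varrho_{\mathfrak p}$, where
$$\varrho_{\mathfrak p}=\begin{cases}(1-\mathrm N\mathfrak p^{-1})^{-1}&\text{if }\mathfrak p\mid x_1x_2x_3,\\1-(\mathrm N\mathfrak p-1)^{-2}&\text{otherwise.}\end{cases}$$
Its average over $x_3$ is $\omega_{\mathfrak w}(x_1x_2)$. So for the product of these two measures,
$$\Phi_e(u)=\int\bigl(u(x_1)+u(x_2)+u(x_3)\bigr)^2 .$$

Every $\mathfrak p\mid\mathfrak w$ has $\mathrm N\mathfrak p\ge3$. So $\prod\varrho_{\mathfrak p}$ is bounded below independently of $w$, and we may replace it by $1$. The part $u'$ of $u$ with mean zero along $O/\mathfrak w$ then contributes the separate term $3\int b_eu'^2$. We may therefore assume that $\mathbb B=\mathsf B$.

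Our quadratic form is now nonnegative. It is the sum of $3\sum_e\int b_e\,y(\cdot\,;e)^2$ and a form given by a compact operator, and the $f_\iota$ lie in a finite-dimensional space. By the Fredholm alternative it suffices to show that the form has no nonzero null vector.

For a null vector and each $e\in E$, the function $u$ inside $\Phi_e$ satisfies $u(x_1)+u(x_2)+u(x_3)=0$ almost everywhere. Once the absolute values of the $x_i$ are given, their angular components are uniform and pairwise independent. Taking variances, we see that $u$ depends only on the coordinates $\log|x_v|$.

Differentiate the equation, in the sense of distributions, once in a coordinate of $x_1$ and once in a coordinate of $x_2$. This shows that all second derivatives of $u$ vanish in the interior of the cube. Hence
$$y(x;e)=q_0(e)+\sum_vq_v(e)\log|x_v|\qquad\text{with }q_0,q_v\in\mathcal P.$$
The equation becomes
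$$3q_0(e)-\sum_vq_v(e)P_1((\alpha_e)_v)+\sum_\iota f_\iota(e)g_\iota(\alpha_e)=0\qquad(e\in E).$$
By Lemma 11, $y$ and the $f_\iota$ are zero. ∎

The inequality remains true, with the same $c_0$, when $y$ and the $f_\iota$ take values in a real Hilbert space.

## 6. Counting solutions of $c-\alpha_ea=m_1m_2m_3$

We use two classical estimates.

*Mitsui's theorem* ([Mi], in the form stated in [Ka, §1.2]). Fix $C>1$. Let $\mathsf C\subset K\otimes\mathbb R$ be a convex open set in the ball of radius $T$, and let $\mathrm N\mathfrak r<(\log T)^C$. Then, for each invertible class modulo $\mathfrak r$, the sum of $\log\mathrm Nx$ over the prime elements $x\in\mathsf C$ in that class is
$$c_K\frac{\mathrm{vol}(\mathsf C)}{\varphi(\mathfrak r)}+O\bigl(T^de^{-c'\sqrt{\log T}}\bigr).$$
Here $\varphi(\mathfrak r)=\#(O/\mathfrak r)^\times$, the constant $c_K>0$ depends only on $K$, and $c'>0$ and the implied constant depend only on $K$ and $C$.

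*The large sieve* [Hu]. For complex numbers $b_x$ indexed by the $x\in O$ with all $|x_v|\le Z$,
$$\sum_{\mathrm N\mathfrak r\le R}\ \sum_{\psi\text{ primitive mod }\mathfrak r}\Bigl|\sum_xb_x\psi(x)\Bigr|^2\ll_K(Z^d+R^2)\sum_x|b_x|^2.$$
As in Linnik's work on the least nonresidue, we shall apply this to a power of a short character sum.

We choose three parameters in order: $\delta>0$ small, then $\varepsilon>0$ small in terms of $\delta$, then $T$ large in terms of both. Implied constants may depend on $K,n,\alpha,\eta,\beta,E,R_0$, but not on these three parameters unless indicated. Put $w=\delta^{-4}$ and $W=\max\omega_{\mathfrak w}$. Then $W\ll(\log\delta^{-1})^d$.

Let $\mathcal A$ and $\mathcal C$ be the sets of prime elements $x$ that satisfy, for all $v$,
$$|x_v/T-1|<\varepsilon\qquad\text{and}\qquad|x_v/T-1-3\varepsilon|<\varepsilon$$
respectively. Give each set the probability measure proportional to $\log\mathrm Nx$. Each point then has mass $\asymp_\varepsilon T^{-d}\log T$. For small $\varepsilon$, distinct elements of $\mathcal A\cup\mathcal C$ generate distinct ideals, since the units are discrete.

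Let $\mathbf a=(a_1,\dots,a_{4n},c_1,\dots,c_{4n})$ be a random point of $\mathcal A^{4n}\times\mathcal C^{4n}$. Put $a=\prod a_i$ and $c=\prod c_i$.

Let $\mathcal M$ be the set of $m\in O$ prime to $\mathfrak g$ with $m/T^{4n/3}\in\mathsf B$. Give it the probability measure $\mu(m)=(C_T\mathrm Nm)^{-1}$. By lattice point counting, $C_T$ tends to a positive limit, and the points $(m/T^{4n/3},\,m\bmod\mathfrak w)$ become equidistributed in $\mathbb B$.

We can therefore partition $\mathbb B$ into measurable cells $\mathbb B_m$ of measure $\mu(m)$ as follows: outside a set of measure $o(1)$, the points of $\mathbb B_m$ lie within $o(1)$ of the point attached to $m$. Through these cells we regard functions on $\mathcal M$ as functions on $\mathbb B$. Let $\bar k_e(m_1,m_2)$ be the average of $k_e$ on $\mathbb B_{m_1}\times\mathbb B_{m_2}$.

For $e\in E$, let $\Omega_e$ be the set of tuples $(\mathbf a,m_1,m_2,m_3)$ with $m_i\in\mathcal M$ and
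$$c-\alpha_ea=m_1m_2m_3.$$
Give each tuple the mass $C_T^{-2}\,\mathrm{Prob}(\mathbf a)$. This measure is symmetric in the $m_i$.

For a set $J$ of coordinates of $\mathbf a$, let $\mathcal D_{e,J}(\mathbf a_J,m_1,m_2)$ be the density of its marginal with respect to $\mathrm{Prob}(\mathbf a_J)\mu(m_1)\mu(m_2)$. Set
$$\Delta(m_1,m_2)=\max_{e\in E,\ |J|\le2n,\ \mathbf a_J}\bigl|\mathcal D_{e,J}(\mathbf a_J,m_1,m_2)-\bar k_e(m_1,m_2)\bigr|.$$

**Lemma 13.** *The mean of $\Delta$ with respect to $\mu\times\mu$ is $O(\delta^2)$.*

*Proof.* The kernel $k_e$ is bounded, and it is continuous outside a closed null set. So we may replace $\bar k_e$ by the value of $k_e$ at the points attached to $m_1,m_2$, at the cost of $o(1)$ in the mean.

Put $q=m_1m_2$ and $\omega(q)=\mathrm Nq/\varphi(q)$. By definition,
$$\mathcal D_{e,J}=\mathrm Nq\cdot\mathrm{Prob}\bigl(c-\alpha_ea\in q\mathcal M\ \big|\ \mathbf a_J\bigr).$$
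Every prime factor of $\mathfrak g$ divides $\alpha_e$, and $c$ is prime to $\alpha_ea$. So $c-\alpha_ea$ is prime to $\mathfrak gac$. Orthogonality of characters gives
$$\mathrm Nq\cdot\mathrm{Prob}\bigl(q\text{ divides }c-\alpha_ea\ \big|\ \mathbf a_J\bigr)=\omega(q)\sum_{\psi\bmod q}\mathbb E\bigl[\psi(\alpha_ea)\bar\psi(c)\ \big|\ \mathbf a_J\bigr].$$
The expectation for the principal character lies in $[0,1]$. It equals $1$ unless $q$ has a factor in $\mathcal A\cup\mathcal C$.

Let $s(\psi)$ be the larger of the absolute values of the averages of $\psi$ over $\mathcal A$ and over $\mathcal C$. At least $6n$ coordinates of $\mathbf a$ lie outside $J$. So the sum of the remaining expectations is at most
$$\Theta(q)=\sum_{\psi\ne\psi_0}s(\psi)^{6n}$$
in absolute value.

Nonzero elements of an ideal $\mathfrak d$ have size $\gg\mathrm N\mathfrak d^{1/d}$. Hence $\mu(\mathfrak d\mid m)\ll\mathrm N\mathfrak d^{-1}$ for every $\mathfrak d$. The divisor bound then gives
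$$(\mu\times\mu)(\mathfrak r\mid q)\ll\mathrm N\mathfrak r^{-9/10}.\tag{8}$$

Call $(m_1,m_2)$ *exceptional* if $q$ has a factor in $\mathcal A\cup\mathcal C$, or if $(1-\alpha_e)T^{8n/3}/q$ lies within $O(\varepsilon)$ of the boundary of $\mathsf B$ for some $e\in E$. The first event has probability $O_\varepsilon(1/\log T)$, and the second has probability $O(\varepsilon)+o(1)$. Since $(c-\alpha_ea)/T^{4n}=1-\alpha_e+O(\varepsilon)$, we have
$$|\mathcal D_{e,J}-k_e|\le W\mathbf 1_{\rm exceptional}+\bigl(\omega(q)-\omega_{\mathfrak w}(q)\bigr)+\omega(q)\Theta(q).\tag{9}$$

The first term of (9) has mean $O(\delta^2)$ if $\varepsilon\le\delta^2/W$.

The second term is the sum of $1/\varphi(\mathfrak d)$ over the squarefree $\mathfrak d\mid q$ that do not divide $\mathfrak w$. These ideals have norm greater than $w$. By (8) the mean is $O(w^{-1/2})=O(\delta^2)$.

We show that the third term has mean $o(1)$. In the rest of this proof, constants may depend on $\varepsilon$. We have $\mathrm Nq\ll T^{8nd/3}$ and $\omega(q)\ll\log T$.

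Only $O(1)$ elements of $\mathcal A\cup\mathcal C$ divide $q$. So replacing $\psi$ by the primitive character that induces it changes $s(\psi)$ by $O(T^{-d}\log T)$. Hence
$$\Theta(q)\ll T^{-1}+\sum_{\mathfrak r\mid q,\ \mathfrak r\ne O}\Theta^*(\mathfrak r),\qquad\Theta^*(\mathfrak r)=\sum_{\psi\text{ primitive mod }\mathfrak r}s(\psi)^{6n}.$$

The $3n$-th power of the average of $\psi$ over $\mathcal A$ or $\mathcal C$ has the form $\sum b_x\psi(x)$ with $|x_v|\ll T^{3n}$. By unique factorization, $\sum|b_x|^2\ll(T^{-d}\log T)^{3n}$. The large sieve therefore gives
$$\sum_{\mathrm N\mathfrak r\le R}\Theta^*(\mathfrak r)\ll(\log T)^{3n}\bigl(1+R^2T^{-3nd}\bigr).$$
By (8) and dyadic summation, the ideals with $(\log T)^{10n}\le\mathrm N\mathfrak r\ll T^{8nd/3}$ contribute to the mean of $\omega\Theta$ at most
$$O\Bigl((\log T)^{3n+1}\bigl((\log T)^{-9n}+T^{-nd/15}\bigr)\Bigr)=o(1).$$
For the smaller ideals, Mitsui's theorem makes $s(\psi)$ smaller than any fixed negative power of $\log T$. Their contribution is also $o(1)$. ∎

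**Proof of Lemma 10.** Put $\Delta_1(m)=\sum_{m'}\mu(m')\Delta(m,m')$. Call $m$ *good* if $\Delta_1(m)\le\delta$, and *bad* otherwise. By Lemma 13, the bad elements have measure $O(\delta)$.

Let $\mathcal H\subset L^2(\mathcal A^{4n}\times\mathcal C^{4n})$ be the span of the real functions of at most $n$ coordinates. Each $f\in\mathcal H$ has Hoeffding's orthogonal decomposition $f=\sum_{|J|\le n}f_J$, where $f_J$ depends only on $\mathbf a_J$. The number of terms is bounded in terms of $n$.

A product of two such components depends on at most $2n$ coordinates. So for $f,f'\in\mathcal H$, the integral of $ff'$ over the part of $\Omega_e$ with given $m_1,m_2$ is
$$\mu(m_1)\mu(m_2)\Bigl(\bar k_e(m_1,m_2)\langle f,f'\rangle+O\bigl(\Delta(m_1,m_2)\|f\|\,\|f'\|\bigr)\Bigr).\tag{10}$$

Put $z=\alpha_ea/c$, and define
$$f_\iota(e)=p_\iota(z),\qquad y(m;e)=\begin{cases}H(z;m)-\frac13H(z;c)&(m\text{ good}),\\0&(m\text{ bad}).\end{cases}$$
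In $V$, the element $z$ is a linear function of $e$ plus a sum of functions of single coordinates of $\mathbf a$. Hence $f_\iota$ and $y(m;\cdot)$ lie in $\mathcal P\otimes\mathcal H$. Set
$$\mathcal Q=\|y\|^2+\sum_\iota\|f_\iota\|^2,\qquad u_e(m)=y(m;e)+\tfrac13\sum_\iota f_\iota(e)g_\iota(\alpha_e),$$
$$I_e=\int_{\Omega_e}\bigl(u_e(m_1)+u_e(m_2)+u_e(m_3)\bigr)^2.$$
We have no a priori bound for $\mathcal Q$. None is needed, because every error below is measured against $\mathcal Q$ itself.

By symmetry in the $m_i$ and by (10),
$$|I_e-\Phi_e(u_e)|\ll\sum_m\mu(m)\Delta_1(m)\|u_e(m)\|^2\ll\delta\mathcal Q.\tag{11}$$
Here we used that $y$ is supported on the good elements and that $\Delta_1$ has mean $O(\delta^2)$.

We next bound $I_e$ from above. On $\Omega_e$ we have $1-z=m_1m_2m_3/c$. If all three $m_i$ are good, then (4) gives
$$u_e(m_1)+u_e(m_2)+u_e(m_3)=\sum_\iota f_\iota(e)\bigl(g_\iota(\alpha_e)-g_\iota(z)\bigr).$$
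We have $z=\alpha_e+O(\varepsilon)$ in $K\otimes\mathbb R$. So for small $\varepsilon$, the differences on the right are at most $\delta$. Since $\bar k_e\le W$, formula (10) shows that this part of $I_e$ is $O(W\delta\mathcal Q)$.

On the rest of $\Omega_e$ some $m_i$ is bad, and $y$ vanishes there. By symmetry, this part of $I_e$ is bounded by a constant times
$$\int_{m_2\text{ bad}}\Bigl(y(m_1;e)^2+\sum_\iota f_\iota(e)^2\Bigr).$$
By (10), that integral is
$$\ll\sum_m\mu(m)\|y(m;e)\|^2\bigl(W\delta+\Delta_1(m)\bigr)+(W\delta+\delta^2)\sum_\iota\|f_\iota\|^2\ll W\delta\mathcal Q.$$

Thus $I_e\ll W\delta\mathcal Q$. Combining this with (11) and Lemma 12, we obtain
$$c_0\mathcal Q\le\sum_{e\in E}\Phi_e(u_e)\ll\delta(\log\delta^{-1})^d\,\mathcal Q.$$
For small $\delta$ this forces $\mathcal Q=0$.

So each $p_{v,j}(z)$ vanishes as a polynomial in $e$. Its coefficient of $e_3^{n-j}$ is $p_{v,j}(\eta)$, which is therefore zero.

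Since $\beta$ is prime to $\mathfrak g$, and by the choice of $R_0$, the $m\in\mathcal M$ with $\beta m\in\mathcal M$ have measure $\gg1$. Among them, those for which $m$ or $\beta m$ is bad have measure $O(\delta)$. So for some $m$ both are good, and then
$$H(z;\beta)=y(\beta m;e)-y(m;e)=0.$$
The coefficient of $e_3^{n-1}$ in this polynomial is $H(\eta;\beta)$. This proves Lemma 10, and completes the proofs of Lemma 5 and Theorem 1. ∎

## 7. Consequences and special cases

Let $\mathfrak B\subset L^\times$ be the group generated by the binomials $1-\theta$ of Theorem 1.

**Corollary 14.** *For every $a\in L^\times$ and $m\ge1$, there is $s\ge0$ such that $a^{\ell^s}\in\mathfrak B\cdot(L^\times)^{\ell^{s+m}}$.*

*Proof.* By Theorem 1, $a^{1/\ell^m}$ lies in $L(\mathfrak B^{1/\ell^{s+m}})$ for some $s$. Apply Kummer theory of exponent $\ell^{s+m}$. ∎

If $F\subset L$ is a subfield and $F'/F$ is an abelian $\ell$-extension, then $F'L\subset L^{\rm ab}_\ell$. Taking $F=K$ and letting $\ell$ vary, we obtain an explicit field that contains all the ray class fields of $K$.

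**Corollary 15.** *The maximal abelian extension of $K$ is contained in the field generated over $K$ by the solutions $x$ of*
$$(1-x^{N})^{N}=z,$$
*where $z\in K-\{0,1\}$ and $N$ runs over the prime powers.*

*Proof.* For each $\ell$ this field contains every $\theta$ of Theorem 1, and hence contains $L$. For $N=\ell^n$ it contains the $N$-th roots of $1-\theta$ whenever $\theta^N\in K-\{0,1\}$. The relation $1-\theta=\prod_{\theta'^\ell=\theta}(1-\theta')$ then gives all higher $\ell$-power roots. ∎

Let us look at $K=\mathbb Q$ with $\ell$ odd. The numbers $1-\zeta$ with $\zeta\in\mu_{\ell^\infty}$ are real up to roots of unity. So complex conjugation acts by $-1$ on the Galois group of the Kummer extension of $\mathbb Q(\mu_{\ell^\infty})$ generated by their roots and by $L$. Hence neither the Soulé characters nor the $\rho_z$ detect the even part of the Iwasawa module of $\mathbb Q(\mu_{\ell^\infty})$.

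For an irregular prime such as $37$, the even part is nonzero even when ramification is allowed only at $\ell$. Theorem 1 shows that it is nevertheless detected, on $G_L$, by the characters $\tilde\chi^z_m$ at rational numbers $z$.

Our proof gives no control of the exponent $s$ in Corollary 14, nor of the points $z$ needed to reach a given extension. We leave the following open.

**Question 16.** Can one always take $s=0$? Equivalently, do the binomials generate $L^\times/(L^\times)^\ell$?
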